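\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Int}{\mathrm{int}}

\begin{document}

\title[Tunnel number and degree-one maps]{Tunnel number, bridge number and degree-one maps between knot exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a degree-one map between the exteriors of two knots in $S^3$ can increase the tunnel number by an arbitrarily large amount, and that the target knot can be chosen to be hyperbolic. So the theorems of Schirmer and Li on connected sums and satellites do not extend to general degree-one maps. We also show that bridge number is monotone under degree-one maps if and only if the meridional rank conjecture of Cappell and Shaneson holds for knots.
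\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

For a compact orientable 3--manifold $M$, we write $g(M)$ for the Heegaard genus and $r(M)$ for the rank of $\pi_1(M)$. A knot $k$ in $S^3$ with exterior $E(k)$ has tunnel number $t(k)=g(E(k))-1$. We write $b(k)$ for its bridge number, and $w(k)$ for its meridional rank, which is the least number of meridians that generate $\pi_1(E(k))$. One always has $r(E(k))\le t(k)+1$ and $w(k)\le b(k)$. The meridional rank conjecture of Cappell and Shaneson \cite[Problem 1.11]{Ki} says that $w(k)=b(k)$.

We say that $k$ \emph{dominates} $k'$ if there is a map $(E(k),\partial E(k))\to(E(k'),\partial E(k'))$ of degree one. For example, a connected sum dominates its summands and a satellite knot dominates its pattern knot. A dominating knot is expected to be the more complicated of the two. This is true for the Seifert genus, the simplicial volume and the rank of the knot group, see \cite{BBRW}. Here is what is known for tunnel number and bridge number.

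(1) Schubert \cite{Schu} proved that $b(k_1\# k_2)=b(k_1)+b(k_2)-1$. Tunnel number is much less regular. Morimoto \cite{Mo} and Kobayashi \cite{Ko} showed that it can degenerate under connected sum, and Li and Qiu \cite{LQ} found nontrivial knots with $t(k_1\# k_2)\le t(k_1)$. They asked whether the inequality can be strict, and pointed out that this would give a degree-one map that increases Heegaard genus.

(2) Schirmer \cite{Schi} proved that it cannot be strict. Li \cite{L3} then proved that the tunnel number of any satellite knot is at least that of its pattern knot. He presented this as evidence for the old conjecture that degree-one maps between closed 3--manifolds do not increase Heegaard genus, see also \cite{BW}.

(3) A degree-one map is onto on fundamental groups, so it can increase the genus only if the target has rank smaller than genus. Manifolds with this property were found by Boileau and Zieschang \cite{BZ}, Schultens and Weidmann \cite{SW1} and Li \cite{L2}. These papers do not give knot exteriors in $S^3$, nor degree-one maps from manifolds of smaller genus.

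Thus tunnel number and bridge number are both monotone under the two standard kinds of domination, and one is led to the general problem.

\begin{question}\label{Q}
Suppose that $k$ dominates $k'$. Is $t(k)\ge t(k')$? Is $b(k)\ge b(k')$?
\end{question}

Our main theorem answers the first question.

\begin{theorem}\label{Tmain}
There is a number $\epsilon>0$ with the following property. For any integer $n$, there are knots $k$ and $k'$ in $S^3$ such that
\begin{enumerate}
\item $k$ dominates $k'$,
\item $k'$ is hyperbolic, and
\item $t(k')\ge(1+\epsilon)\,t(k)+n$.
\end{enumerate}
\end{theorem}

The second question turns out to be the problem of Cappell and Shaneson in another form.

\begin{theorem}\label{Tbridge}
The following are equivalent.
\begin{enumerate}
\item $w(k)=b(k)$ for every knot $k$ in $S^3$.
\item $b(k)\ge b(k')$ whenever $k$ dominates $k'$.
\item There is a constant $C$ such that $b(k)\ge b(k')-C$ whenever $k$ dominates $k'$.
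\end{enumerate}
\end{theorem}

Both theorems come from a result that applies to every knot. It says that a generating set of the knot group becomes geometric in some dominating knot, with an error that depends only on the width of the knot. A $(\gamma,\tau)$--sweep-out of $k'$ is a sweep-out of $S^3$ by possibly singular surfaces of genus $\gamma$, each meeting $k'$ in at most $2\tau$ points, see Definition~\ref{Dsweep}.

\begin{theorem}\label{Tdom}
Let $k'$ be a nontrivial knot with a $(\gamma,\tau)$--sweep-out.
\begin{enumerate}
\item $k'$ is dominated by a knot $k$ with $t(k)\le r(E(k'))+\gamma+\tau+2$.
\item If $\gamma=0$, then $k'$ is dominated by a knot $k$ with $b(k)\le w(k')+\tau+1$.
\end{enumerate}
\end{theorem}

The point is that the width can stay bounded while the tunnel number or the bridge number grows. The dominating knot is obtained by band surgeries on the preimage of $k'$ under a self-map of $S^3$. The ambient manifold is never changed, and this is how we stay among knots in $S^3$.

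We prove Theorem~\ref{Tdom} in section~\ref{Sdom}. In section~\ref{Sc} we construct hyperbolic knots of bounded width whose tunnel number is much larger than their rank. The proofs are completed in section~\ref{Sproof}.

Two things are left open. We do not decide whether the statements in Theorem~\ref{Tbridge} are true, and we do not control the geometry of the dominating knot.

\begin{question}
Can the knot $k$ in Theorem~\ref{Tmain} be chosen to be hyperbolic too?
\end{question}

\section{Sweep-outs and dominating knots}\label{Sdom}

\begin{notation}
We write $I=[0,1]$, $N(\cdot)$ for an open regular neighborhood, and $\natural$ for boundary connected sum. In this section $k'$ is a fixed oriented nontrivial knot, and we identify $N(k')$ with $\mathbb{R}^2\times k'$. If $F\colon S^3\to S^3$ is smooth and transverse to $k'$, then $L(F)$ denotes the link $F^{-1}(k')$ with the preimage orientation.
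\end{notation}

If $F$ has degree one and $L(F)$ is connected, then the knot $L(F)$ dominates $k'$. A knot is in \emph{$(g,b)$--position} if it meets each handlebody of a genus-$g$ Heegaard splitting of $S^3$ in $b$ trivial arcs. Such a knot has tunnel number at most $g+b-1$, and if $g=0$ it has bridge number at most $b$.

Our tool for changing $L(F)$ is a version of the binding ties of Stallings \cite{St}. Let $\alpha$ be an embedded arc that meets $L=L(F)$ in its endpoints and in at most one other point. Remove from $\alpha$ small neighborhoods of these points. We call $\alpha$ \emph{admissible} if $F$ takes each remaining subarc to a path that is homotopic in $S^3-k'$, relative to its endpoints, into $N(k')-k'$.

\begin{lemma}\label{Lband}
Let $\alpha$ be admissible and let $B$ be a thin 3--ball neighborhood of $\alpha$. Let $T$ be any oriented tangle in $B$ that agrees with $L$ near $\partial B$. Then $F$ is homotopic to a map $F'$, transverse to $k'$, with $L(F')=(L-B)\cup T$. The homotopy is supported near $\alpha$, and $F'(B)\subset N(k')$.
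\end{lemma}

\begin{proof}
After a homotopy that is supported near $\alpha$, away from $L$, and does not change the preimage of $k'$, we have $F(\alpha)\subset N(k')$. So we may assume that $F|_B=(u,v)\colon B\to\mathbb{R}^2\times k'$.

The map $u/|u|\colon\partial B-L\to S^1$ has degree $\pm1$ around each point of $\partial B\cap L$, according to the orientation of $L$. So its class in $H^1(\partial B-L)$ is the restriction of the class in $H^1(B-T)$ that takes the value $1$ on each meridian of $T$. Hence $u/|u|$ extends over $B-T$, and near $T$ we can take the extension to be the angular coordinate of a framing of $T$. This gives a map $u'\colon B\to\mathbb{R}^2$, equal to $u$ near $\partial B$, which has $0$ as a regular value with preimage $T$. Set $F'=(u',v)$ on $B$, and use the linear homotopy from $u$ to $u'$.
\end{proof}

Now fix a decomposition $S^3=V\cup(\Sigma\times I)\cup W$, where $V$ and $W$ are handlebodies of genus $g$. We regard $t\in I$ as a height and call $\Sigma_t=\Sigma\times\{t\}$ a level. A level is \emph{full} if
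$$F_*\colon\pi_1(\Sigma_t-L)\to\pi_1(S^3-k')$$
is onto. We need two observations.

(a) Suppose $x$ and $y$ are points of $L$ with a full regular level strictly between them. Then $x$ and $y$ are joined by a monotone admissible arc. To see this, take any monotone arc from $x$ to $y$, insert a loop in the full level, and tilt the loop slightly so that the arc is monotone again. The new arc is embedded because it is monotone. Since the level is full, its image can be put in any homotopy class.

(b) Suppose the arc $\alpha$ in Lemma~\ref{Lband} is monotone, so that $B$ is a union of level disks. Suppose that each of these disks that meets $L$ also meets $T$. Then full levels remain full. Indeed, the first homotopy in the proof changes $F|_{\Sigma_t}$ only on a disk disjoint from $L$. After it, each level disk $D$ of $B$ is mapped into $N(k')$. So the punctured disk $D-L$ contributes to the image of $\pi_1(\Sigma_t-L)$ the cyclic group generated by a meridian if $D$ meets $L$, and nothing otherwise. It makes the same contribution after the replacement.

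\begin{lemma}\label{Lbridge}
Suppose that $F$ has degree one and that $L=L(F)$ satisfies the following.
\begin{enumerate}
\item $L$ meets $V$ and $W$ in trivial arcs, and the height is a Morse function on $L\cap(\Sigma\times I)$ with distinct critical values.
\item Every level is full and meets $L$ in at most $2b$ points.
\item Some component $L_0$ of $L$ meets every level.
\end{enumerate}
Then $k'$ is dominated by a knot in $(g,b')$--position with $b'\le b+1$.
\end{lemma}

\begin{proof}
First we make $L$ connected. For each component $L_i\ne L_0$, choose a thin slab $\Sigma\times[t_i,t_i']$ that meets $L_i$ and contains no critical point. Choose these slabs to be disjoint. By (a), there is a monotone admissible arc from $L_0$ to $L_i$ in the $i$-th slab. We use Lemma~\ref{Lband} to perform an oriented band surgery along it, with a band whose two sides are monotone. This adds at most two points to each level of the slab, and by (b) all levels remain full. Now $L$ is a knot that meets each level in at most $2b+2$ points.

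Next suppose that some maximum of $L$ in $\Sigma\times I$ lies below some minimum. Then there are a maximum $x$ and a minimum $y$, with $x$ below $y$, that have no critical point at a height between them. We will remove $x$ and $y$ and keep $L$ connected.

Consider the oriented band surgery along a monotone arc from $x$ to $y$, which replaces the cap at $x$ and the cup at $y$ by two monotone strands. One of these strands is oriented upward and the other downward. The surgery splits the knot into two components, each containing one of the two strands. Let $L_1$ be the component containing the upward strand. The closed curve $L_1$ must cross a level between $x$ and $y$ downward as well, and it does so along a strand $s$ of the old knot. The strand $s$ can be chosen without reference to the arc, since the way in which the strands are connected does not depend on the arc. The downward strand of the band lies in the other component. So if we reconnect it with $s$, by interchanging the upper halves of these two strands, then we get a knot again.

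By (a), applied twice, there is a monotone admissible arc $\alpha$ that runs from $x$ through a point of $s$ to $y$. The band surgery and the reconnection can both be done in a neighborhood $B$ of $\alpha$, and they replace $L\cap B$ by three monotone arcs. We apply Lemma~\ref{Lband} to this tangle. The new $L$ is a knot with two fewer critical points, and by (b) all levels remain full. A level between $x$ and $y$ now meets $L$ in the same number of points as a level just below $x$. So the bound $2b+2$ still holds.

After finitely many steps, all minima of $L$ in $\Sigma\times I$ lie below all maxima. A level between the minima and the maxima gives the required position. The map has only been changed by homotopies, so its degree is still one.
\end{proof}

\begin{definition}\label{Dsweep}
Let $\gamma\ge0$ and $\tau\ge1$, and let $S_\gamma$ be the closed oriented surface of genus $\gamma$. A \emph{$(\gamma,\tau)$--sweep-out} of $k'$ is a smooth map $f\colon S_\gamma\times I\to S^3$ such that
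\begin{enumerate}
\item $f_0$ and $f_1$ are constant maps to points outside $k'$, and $f$ has degree one, and
\item $f$ is transverse to $k'$, the height is a Morse function on $f^{-1}(k')$, and each $f_t^{-1}(k')$ has at most $2\tau$ points.
\end{enumerate}
\end{definition}

We will use the following move several times. Suppose a torus summand of a surface is mapped to $S^3$ by a projection onto a circle followed by a loop $\ell$. Let $\ell_t$ be a generic homotopy of $\ell$. It crosses $k'$ at finitely many times, in one point each time. Near each crossing, perturb the map so that the fibers of the projection go to small circles normal to $\ell_t$. Then a thin tube passes through $k'$, and the torus meets $k'$ in at most two points at any time. We call this a \emph{loop move}. Its image lies in a small neighborhood of a 2--dimensional set, so it contributes nothing to the degree.

\begin{proof}[Proof of Theorem~\ref{Tdom}]
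Suppose that $\pi_1(S^3-k',*)$ is generated by loops $x_1,\dots,x_r$ and meridians $\mu_1,\dots,\mu_m$, where $r\ge0$ and $m\ge1$. Set $g=\gamma+r+1$ if $r>0$, and $g=\gamma$ if $r=0$. We show that $k'$ is dominated by a knot in $(g,b')$--position with $b'\le m+\tau+1$. Part (1) is the case $r=r(E(k'))$, $m=1$, and part (2) is the case $r=0$, $m=w(k')$.

Let $f$ be the sweep-out, and choose a point of $S_\gamma$ whose track misses $k'$. By dragging a small disk about this point back along its track, we may assume that $f$ is a based homotopy from the constant map $*$ to itself. This creates no new intersection with $k'$.

View the standard genus-$g$ splitting of $S^3$ as a connected sum of standard splittings, with Heegaard surface
$$\Sigma=S_\gamma\,\#\,T_0\,\#\cdots\#\,T_r\,\#\,P_1\,\#\cdots\#\,P_m.$$
Here the $P_j$ are 2--spheres and the $T_i$ are tori, and we omit $T_0$ if $r=0$. Each $T_i$ has two projections $u_i,v_i\colon T_i\to S^1$, such that $u_i$ extends over the solid torus on the $V$ side and $v_i$ extends over the solid torus on the $W$ side. We collapse the connected sum curves, and the disks that they bound in $V$ and $W$. It then suffices to define based maps on the summands separately.

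The map on $P_j$ does not depend on $t$. It takes $P_j$ to a small sphere that meets $k'$ in two points, joined to $*$ by a path. We choose the path so that the twice-punctured sphere carries $\mu_j$. On both the $V$ side and the $W$ side, we extend this map over a 3--ball using the small ball bounded by the sphere. The preimage of $k'$ in each of these balls is one trivial arc.

At $t=0$, we map $T_i$ by $x_i\circ u_i$ for $1\le i\le r$, and we map $T_0$ and $S_\gamma$ to $*$. These maps extend over the $V$ side with image disjoint from $k'$. As $t$ increases, we first run the sweep-out $f$ on $S_\gamma$ and keep the other summands fixed. Then, for $i=1,\dots,r$ in turn, we make two based loop moves:
\begin{enumerate}
\item[(i)] change the map on $T_{i-1}$ from the constant map to $x_i\circ v_{i-1}$;
\item[(ii)] change the map on $T_i$ from $x_i\circ u_i$ to the constant map.
\end{enumerate}
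Both moves are possible because $S^3$ is simply connected. At the end, the map on each $T_i$ factors through $v_i$ and the map on $S_\gamma$ is constant. So these maps extend over the $W$ side with image disjoint from $k'$.

We have defined a map $F\colon S^3\to S^3$. Apart from the sweep-out $f$, its image lies in small balls and in a small neighborhood of a 2--dimensional set. By counting the preimages of a point outside these sets, we see that $\deg F=\deg f=1$.

At every time, each $x_i$ is carried by a torus that is not moving, and $\mu_j$ is carried by $P_j$. So every level is full. The spheres $P_j$ give $m$ components of $L(F)$, each of which meets every level in two points. The rest of a level meets $L(F)$ in at most $2\tau$ points, since only one summand moves at a time. So Lemma~\ref{Lbridge} applies with $b=m+\tau$.
\end{proof}

We say that a 3--manifold has \emph{width at most $\gamma$} if it can be built from a 3--ball by attaching 1--handles and 2--handles one at a time, in any order, so that at every stage the boundary is connected and has genus at most $\gamma$.

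\begin{lemma}\label{Lwidth}
If $E(k')$ has width at most $\gamma$, then $k'$ has a $(\gamma,1)$--sweep-out.
\end{lemma}

\begin{proof}
Let $R_0,\dots,R_q$ be the boundaries of the successive stages, so that $R_0$ is a sphere and $R_q=\partial E(k')$. By a \emph{pinch} onto $R_i$ we mean a degree-one map $S_\gamma\to R_i$ that collapses a subsurface with one boundary circle to a point and is injective elsewhere. Up to homotopy in $R_i$, any two pinches onto $R_i$ differ by a homeomorphism of $S_\gamma$.

Suppose that $R_{i+1}$ is obtained from $R_i$ by a 2--handle $D^2\times I$. Push the annulus $\partial D^2\times I\subset R_i$ across the handle onto $(D^2\times\partial I)\cup(\{0\}\times I)$. Since $R_{i+1}$ is connected, we can then slide the two ends of the arc $\{0\}\times I$ together in $R_{i+1}$. A torus summand of $R_i$ is now mapped through a loop, which we contract by a loop move. This is a homotopy from a pinch onto $R_i$ to a pinch onto $R_{i+1}$. It covers the handle once, contributes nothing else to the degree, and meets $k'$ in at most two points at any time. For a 1--handle we run the same homotopy backward. After composing with homeomorphisms of $S_\gamma$, these homotopies can be concatenated.

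We begin by expanding a constant map across the 3--ball to a pinch onto $R_0$. We end by shrinking the torus $R_q$ through $N(k')$ onto a longitude disjoint from $k'$, and contracting the longitude by a loop move. The knot can be made to leave the shrinking solid torus with at most two intersection points at any time. The whole homotopy covers a generic point of $S^3$ once.
\end{proof}

\section{The construction}\label{Sc}

We first construct a submanifold $X$ of $S^3$ whose rank is smaller than its genus. The idea is to attach pieces to a handlebody so that conjugates of certain relators become available at no cost. This is related to the way in which the meridians of a bridge presentation are absorbed in \cite{LQ} and \cite{SW2}.

Let $J$ be the trefoil in 2--bridge position, and let $a$ be the upper tunnel, which joins the two maxima. The endpoints of $a$ divide $J$ into two arcs $e_1$ and $e_2$. The manifold $Q=S^3-N(J\cup a)$ is a handlebody of genus two. Let $c\subset\partial Q$ be a meridian of $a$, and let $A$ be an annular neighborhood of $c$ in $\partial Q$. We need the following properties.
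\begin{enumerate}
\item[(Q1)] Attaching a 2--handle to $Q$ along $c$ gives $E(J)$.
\item[(Q2)] Every essential disk in $Q$ meets $c$ at least twice, and $c$ is not a proper power in $\pi_1(Q)$. Otherwise, by (Q1), the trefoil group would be cyclic, or be a nontrivial free product, or have torsion.
\item[(Q3)] $Q$ is obtained from a solid torus, in which $A$ is a longitudinal annulus, by drilling out an arc disjoint from $A$. Indeed, $a\cup e_1$ is a 1--bridge knot, so its exterior is such a solid torus, and the arc is $e_2$.
\end{enumerate}

By \cite{BZ}, there is a closed irreducible Seifert fibered space $M_0$ with $r(M_0)=2$ and $g(M_0)=3$. Let $H$ be one handlebody of a genus-three splitting of $M_0$. Let $s_1,s_2,s_3\subset\partial H$ bound a complete system of meridian disks of the other handlebody. Choose $x,y\in\pi_1(H)$ whose images generate $\pi_1(M_0)$. Since $\pi_1(H)$ is finitely generated, it is generated by $x$, $y$ and finitely many conjugates
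$$z_j\,s_{i(j)}\,z_j^{-1},\qquad j=1,\dots,m.$$
By adding to this list, we may assume that each of $s_1,s_2,s_3$ occurs in it at least twice. Choose disjoint annuli $A_1,\dots,A_m$ in $\partial H$, with the core of $A_j$ parallel to $s_{i(j)}$. For each $j$, glue a copy $Q_j$ of $Q$ to $H$ by identifying $A$ with $A_j$. We call the resulting manifold $X$.

We say that a 3--manifold is \emph{good} if it is the exterior of a handlebody of genus at least two in $S^3$, its boundary is incompressible, and it contains no incompressible torus. A good manifold is irreducible, since it lies in $S^3$ and has connected boundary.

\begin{lemma}\label{Lgood}
$X$ is good.
\end{lemma}

\begin{proof}
Embed $H$ in $S^3$ in the standard way. Attaching a solid torus along a longitudinal annulus only thickens $H$. So by (Q3), $X$ is obtained from a standard handlebody by drilling out $m$ arcs. Its complement is a handlebody of genus $m+3$.

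Suppose $D$ is a compressing disk for $\partial X$, chosen to meet $\bigcup A_j$ minimally. The annuli are incompressible, so the intersection consists of spanning arcs of the annuli. If it is nonempty, an outermost arc cuts off a disk in $H$ or in some $Q_j$ whose boundary crosses one annulus $A_j$ once and misses the others. In $Q_j$ this contradicts (Q2). In $H$ it is impossible because $A_j$ is parallel to another of the annuli. So $D$ misses the annuli, and it is an essential disk of $H$ or of some $Q_j$. By (Q2), it lies in $H$. Then $\partial D$ is disjoint from $s_1\cup s_2\cup s_3$ after isotopy, so it also bounds a disk in the other handlebody of $M_0$. This is impossible, because a minimal genus splitting of $M_0$ is irreducible.

Suppose $T$ is an incompressible torus in $X$, chosen to meet $\bigcup A_j$ minimally. Since $T$ does not lie in a handlebody, some component $R$ of some $T\cap Q_j$ is an incompressible annulus with $\partial R\subset A_j$. The union of $R$ and a subannulus of $A_j$ is a torus that carries a nontrivial element of $\pi_1(Q_j)$, so it bounds a solid torus in the handlebody $Q_j$. Since $c$ is not a proper power, $R$ is parallel into $A_j$. This contradicts minimality.
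\end{proof}

\begin{lemma}\label{Lgap}
$r(X)\le 2m+2$ and $g(X)\ge 2m+3$.
\end{lemma}

\begin{proof}
The group $\pi_1(X)$ is generated by $\pi_1(H)$ and the groups $\pi_1(Q_j)$, which we base so that $s_{i(j)}\in\pi_1(Q_j)$. Consider the subgroup generated by $x$, $y$ and the rank-two groups $z_j\pi_1(Q_j)z_j^{-1}$. It contains every $z_js_{i(j)}z_j^{-1}$, so it contains $\pi_1(H)$. Hence it contains every $z_j$, and therefore every $\pi_1(Q_j)$. This gives the first inequality.

For the second, attach 2--handles to $X$ along both curves of $\partial A_j$, for every $j$, and cap off any boundary spheres by balls. These operations do not increase the Heegaard genus. Each $A_j$ extends to a sphere in the new manifold. Cutting along this sphere and capping off has the effect of attaching a 2--handle along $A_j$ on each side. By (Q1), the new manifold is the connected sum of $M_0$ and $m$ copies of $E(J)$. Heegaard genus is additive under connected sum \cite{H,CG}, and $g(E(J))=2$. So $g(X)\ge3+2m$.
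\end{proof}

Next we combine many copies of $X$ in such a way that the width stays bounded. As in \cite{L2}, the genus is controlled by a theorem of Li, which we state in the form that we need.

\begin{theorem}[Li \cite{L1}]\label{TLi}
Let $M_1$ and $M_2$ be compact orientable irreducible 3--manifolds with incompressible boundary, neither of which is an $I$--bundle. Let $F_i$ be a component of $\partial M_i$, with $F_1\cong F_2$. There are nonempty finite sets $\mathcal U_i$ of essential curves in $F_i$ and a number $K$ with the following property. If the distance between $\phi(\mathcal U_1)$ and $\mathcal U_2$ in the curve complex exceeds $K$, where $\phi\colon F_1\to F_2$ is a homeomorphism, then
$$g(M_1\cup_\phi M_2)=g(M_1)+g(M_2)-g(F_1).$$
\end{theorem}

The hypothesis on distance holds after $\phi$ is composed with a high power of any pseudo-Anosov map \cite{MM}. The middle piece in the next lemma is obtained by drilling parts of the spines of a high-distance splitting, a device that we take from \cite{LQ}.

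\begin{lemma}\label{Lglue}
Let $X_1$ and $X_2$ be good, and let $e\in\{1,2\}$. There is a genus-$e$ handlebody in $S^3$ whose exterior $Y$ has the following properties.
\begin{enumerate}
\item $Y$ is obtained from $X_1\,\natural\,X_2$ by attaching 2--handles, with connected boundary at every stage.
\item $g(Y)\ge g(X_1)+g(X_2)$.
\item If $e=2$, then $Y$ is good. If $e=1$, then $Y$ is the exterior of a hyperbolic knot.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_i$ be the genus of $\partial X_i$. By \cite{MMS}, there is a knot $\kappa$ in $S^3$ whose exterior has a Heegaard splitting $C\cup_S W$ of genus $h_1+h_2$ and distance at least $3$. Here $W$ is the handlebody, and it is standardly embedded in $S^3$ by \cite{W}. So the interior of $W$ contains unknotted handlebodies $W_1$ and $W_2$, of genera $h_1$ and $h_2$ and separated by a sphere in $S^3$, such that $W$ is a regular neighborhood of the union of $W_1$, $W_2$ and an arc joining them. Let $\Gamma=\kappa$ if $e=1$. If $e=2$, let $\Gamma$ be the union of $\kappa$ and one tunnel in a spine of $C$. Set
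$$Z=S^3-\big(N(\Gamma)\cup\Int(W_1)\cup\Int(W_2)\big).$$

The surface $S$ splits $Z$ into two nontrivial compression bodies. Their compressing disks are compressing disks of $C$ and of $W$, so this splitting also has distance at least $3$. By \cite{H,CG} and \cite[Theorem 3.1]{Scha}, $Z$ contains no essential sphere, disk, annulus or torus.

Each $V_i=S^3-\Int(W_i)$ is a handlebody, and $Z\cup N(\Gamma)=V_1\#V_2$. In particular,
$$g(Z)\ge g(V_1\#V_2)=h_1+h_2.$$
Since $X_i$ is a handlebody exterior, we can glue it to $\partial W_i=\partial V_i$ so that $V_i\cup X_i=S^3$. This remains true if the gluing map is composed with a homeomorphism of $\partial V_i$ that extends over $V_i$. For any such gluing maps, $Y=X_1\cup Z\cup X_2$ is the exterior of $\Gamma$ in $S^3\#S^3=S^3$.

There are pseudo-Anosov maps of $\partial V_i$ that extend over $V_i$ \cite{FL}. We use a high power of such a map first to glue $X_1$ to $Z$, and then to glue $X_2$ to $X_1\cup Z$. None of these manifolds is an $I$--bundle, so Theorem~\ref{TLi} gives
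$$g(Y)=g(Z)+g(X_1)+g(X_2)-h_1-h_2\ge g(X_1)+g(X_2).$$
This proves (2).

The part of $Y$ on the $W$ side of $S$ is $X_1\,\natural\,X_2$. The rest is a compression body with connected negative boundary. This proves (1).

The three pieces of $Y$ are irreducible and have incompressible boundary, so the same is true of $Y$. Since $Z$ contains no essential annulus, an incompressible torus in $Y$ can be isotoped into one of the pieces. It cannot lie in $X_i$, so it lies in $Z$ and is parallel to $\partial Y$. Thus $Y$ is good if $e=2$. If $e=1$, then $Y$ is an atoroidal knot exterior that contains a closed incompressible surface of genus at least two. So the knot is neither trivial nor a torus knot, and it is hyperbolic by Thurston's theorem \cite{T}.
\end{proof}

\begin{lemma}\label{Ltarget}
Let $g_0=g(X)$. For every $p\ge2$, there is a hyperbolic knot $k'_p$ in $S^3$ such that
$$g(E(k'_p))\ge p\,g_0,\qquad r(E(k'_p))\le p\,(g_0-1),$$
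and $E(k'_p)$ has width at most $2g_0$.
\end{lemma}

\begin{proof}
Let $Y_1=X$. For $1\le j<p$, let $Y_{j+1}$ be the manifold given by Lemma~\ref{Lglue} for the pair $Y_j$, $X$. We take $e=2$ if $j+1<p$, and $e=1$ in the last step. Then $Y_p$ is the exterior of a hyperbolic knot $k'_p$, and $g(Y_p)\ge p\,g_0$. Attaching 2--handles does not increase the rank, so $r(Y_p)\le p\,r(X)\le p\,(g_0-1)$ by Lemma~\ref{Lgap}.

A minimal genus splitting builds $X$ from a ball by $g_0$ one-handles followed by 2--handles, with connected boundary at every stage. Attaching the same handles to a disk in $\partial Y_j$ gives $Y_j\,\natural\,X$, and further 2--handles give $Y_{j+1}$. Each $\partial Y_j$ has genus at most $g_0$. So the boundary has genus at most $2g_0$ throughout.
\end{proof}

\section{Proof of the main theorems}\label{Sproof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $k'_p$ be the hyperbolic knot in Lemma~\ref{Ltarget}. By Lemma~\ref{Lwidth}, it has a $(2g_0,1)$--sweep-out. By part (1) of Theorem~\ref{Tdom}, it is dominated by a knot $k_p$ with
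$$t(k_p)\le p\,(g_0-1)+2g_0+3.$$
On the other hand, $t(k'_p)\ge p\,g_0-1$. Let $\epsilon=1/g_0$. Then
$$t(k'_p)-(1+\epsilon)\,t(k_p)\ge \frac{p}{g_0}-1-(1+\epsilon)(2g_0+3),$$
which is at least $n$ when $p$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tbridge}]
Assume (1), and suppose that $k$ dominates $k'$. We may assume that $k'$ is nontrivial. The map is onto on fundamental groups. Its restriction to the boundary tori has degree one, so it takes the meridian of $k$ to a slope on $\partial E(k')$. Dehn filling along this slope gives a simply connected manifold, so the slope is the meridian by Property P \cite{KM}. Hence $b(k)\ge w(k)\ge w(k')=b(k')$, which is (2). It is clear that (2) implies (3).

Now suppose that (1) fails, and let $\kappa$ be a knot with $w=w(\kappa)<b=b(\kappa)$. Let $k'_p$ now denote the connected sum of $p$ copies of $\kappa$. By \cite{Schu},
$$b(k'_p)=p\,(b-1)+1.$$
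The group of $k'_p$ is an amalgamated product of the groups of the summands over a common meridian. After conjugation, the $w$ generating meridians of each summand include this common meridian. So
$$w(k'_p)\le p\,(w-1)+1.$$

Put the $p$ copies of $\kappa$ in $b$--bridge position, one above another. Join the highest maximum of each copy to the lowest minimum of the next by a vertical band. Every level sphere meets the resulting knot $k'_p$ in at most $2b$ points, so $k'_p$ has a $(0,b)$--sweep-out. By part (2) of Theorem~\ref{Tdom}, $k'_p$ is dominated by a knot $k_p$ with $b(k_p)\le p\,(w-1)+b+2$. Therefore
$$b(k'_p)-b(k_p)\ge p\,(b-w)-b-1.$$
This is unbounded, so (3) fails.
\end{proof}

\begin{remark}
Theorem~\ref{Tmain} passes to closed manifolds by Dehn filling. The map preserves meridians and longitudes, so it extends to a degree-one map between the $1/q$--surgeries on $k$ and $k'$. Filling never increases the Heegaard genus, and for the hyperbolic knot $k'$ it lowers the genus by at most one for all but finitely many $q$ \cite{RS}.
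\end{remark}

\end{document}
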